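\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{main}{Main Theorem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathcal H}
\newcommand{\K}{\mathcal K}
\newcommand{\F}{\mathcal F}
\newcommand{\RR}{\mathcal R}
\newcommand{\ch}{\mathcal C}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Connectedness of cells of type B]{Kazhdan--Lusztig cells of type B with unequal parameters are connected}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every left cell of the Weyl group of type $B_n$ is left-connected, for every $n$ and every positive weight function. This settles the weighted form of Lusztig's connectedness conjecture in finite type B. The main combinatorial step is that the fibres of domino insertion, for any $2$-core, are connected in the weak order.
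\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection{}
A subset of a Coxeter group is \emph{left-connected} if any two of its elements are joined, inside the subset, by a sequence of left multiplications by simple reflections. Lusztig conjectured that the left cells of an affine Weyl group have this property (see \cite{As}). Shi proved it in affine type A \cite{S1}. He later studied the conjecture for weighted Coxeter groups, and verified it for various cells of the quasi-split groups of affine type C (see for example \cite{S2}).

The weighted question is already nontrivial for finite groups, where type B is the only family of unbounded rank that admits unequal parameters. Let $W_n$ be the Weyl group of type $B_n$, with weight $b$ on the sign change $s_0$ and weight $a$ on $s_1,\dots,s_{n-1}$. For $b=a$ and for $b>(n-1)a$, connectedness can be read off from the work of Garfinkle \cite{Ga} and of Bonnaf\'e and Iancu \cite{BI}, respectively. We prove it for all weights.

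\begin{main}
For all $n$ and all positive integers $a,b$, every left cell of $W_n$ is left-connected.
\end{main}

The conjecture for affine Weyl groups is not addressed here.

\subsection{}
Bonnaf\'e, Geck, Iancu and Lam \cite{BGIL} conjectured that the cells of $W_n$ are given by domino insertion. Connectedness is not a formal consequence of this. Bonnaf\'e \cite{Bo} found relations of Knuth type, each a multiplication by a simple reflection, but they do not generate the fibres of domino insertion (see the erratum to \cite{Bo}). The complete list of relations is due to Ta\c{s}k\i n \cite{Ta}, and it contains infinite families of long moves.

We show that Knuth moves and induction on $n$ connect a fibre unless its shape belongs to one of two explicit families. For those shapes we find the missing edge by sliding a large letter through the word.

\subsection{}
To pass from tableaux to cells we need the description conjectured in \cite{BGIL}, so we include a proof of it. The algebraic input is that the Kazhdan--Lusztig basis is compatible with the filtration by the eigenvalues of $T_{w_0}^2$. For Weyl groups with equal parameters this is known (cf.\ \cite[\S6]{GGOR}), by arguments that rest on positivity. We deduce it for all weights from the eigenvalue equations of Dunkl operators \cite{Op} and Carlson's theorem. The idea of realizing quantum structures through Stokes data appears in \cite{Bl,Xu}, and a close relation between cells and Cherednik algebras was predicted by Bonnaf\'e and Rouquier \cite{BR}.

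\subsection{}
Section~\ref{sec:prelim} fixes notation and Section~\ref{sec:filt} treats the filtration. Section~\ref{sec:domino} is purely combinatorial and can be read on its own. The Main Theorem is proved in Section~\ref{sec:cells}, first for $b/a\notin\Z$ and then for $b/a\in\Z$. We work with right cells throughout; inversion gives the statement for left cells.

\section{Preliminaries on Hecke algebras}\label{sec:prelim}

In this section and the next, $(W,S)$ is any finite Coxeter system, $w_0$ is its longest element, and $L$ is a weight function with positive integer values on $S$. Our conventions are those of \cite{Lu}.

\subsection{Cells}
The Hecke algebra $\HH$ over $\C(v)$ has the basis $T_w$, with $(T_s-v^{L(s)})(T_s+v^{-L(s)})=0$. The Kazhdan--Lusztig element $C_w$ is the bar-invariant element of $T_w+\sum_{y<w}v^{-1}\Z[v^{-1}]T_y$. This basis defines the preorder $\le_R$, the right cells, and the representations that they afford. We identify the irreducible representations of $\HH$ and of $W$. Let $I\subset S$. We use the following facts.
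\begin{enumerate}
\item[(H1)] If $ws>w$, then $ws\le_R w$.
\item[(H2)] If $d$ is minimal in $dW_I$ and $\Gamma$ is a right cell of $W_I$, then $d\Gamma$ lies in a right cell of $W$ \cite[9.11]{Lu}.
\item[(H3)] If $X$ is the set of minimal representatives of $W_I\backslash W$ and $\Gamma$ is a right cell of $W_I$, then $\Gamma X$ is a union of right cells of $W$. Together they afford the representation induced from that of $\Gamma$ \cite{G1}.
\end{enumerate}

\begin{lem}\label{lem:leftright}
If the right cell and the left cell of $w$ afford irreducible representations $E$ and $E'$, then $E=E'$.
\end{lem}

\begin{proof}
Let $e$ be the central idempotent of $E$. The coefficient of $C_w$ in $C_we$ is $1$, and its coefficient in $eC_w$ is $\delta_{E,E'}$.
\end{proof}

\subsection{The full twist}
For a positive root $\alpha$, put $c_\alpha=L(s)$, where $s\in S$ is conjugate to the reflection $s_\alpha$. The central element $\Omega=\sum_{\alpha>0}c_\alpha s_\alpha$ acts on an irreducible representation $E$ by an integer $\omega_E$. The central element $T_{w_0}^2$ acts on $E$ by $v^{2\omega_E}$ \cite[9.2.2]{GP}. Let $e_k\in\HH$ be the spectral idempotent of $T_{w_0}^2$ for the eigenvalue $v^{2k}$, and set
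\[
\HH^{\ge k}=\bigoplus_{j\ge k}\HH e_j,\qquad M_k=\HH^{\ge k}/\HH^{\ge k+1}\cong \HH e_k .
\]

For $v\in\C^\times$ we give the specialization $\HH_v$ the Hermitian form in which the $T_w$ are orthonormal. For real $v$, multiplication by $T_w$ on either side is adjoint to multiplication by $T_{w^{-1}}$. Limits as $v\to\infty$ are taken along the real axis.

\begin{lem}\label{lem:diag}
Let $e$ be a sum of distinct joint spectral idempotents of the full twists of a chain of standard parabolic subgroups. Then the coefficients of $e$ lie in $\Z((v^{-1}))$. As $v\to\infty$, the matrix of multiplication by $e$ in the basis $T_w$ tends to a diagonal projection.
\end{lem}

\begin{proof}
A difference of two distinct powers of $v$ is a unit in $\Z((v^{-1}))$, which gives the first claim. For large real $v$ the matrix is an orthogonal projection, so it is bounded. Its limit is therefore an orthogonal projection $(p_{ij})$ with integer entries. Since $p_{ii}=\sum_jp_{ij}^2$, it is diagonal.
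\end{proof}

\section{The filtration by the full twist}\label{sec:filt}

This section is devoted to the following theorem.

\begin{thm}\label{thm:filt}
\begin{enumerate}
\item There is a function $\kappa:W\to\Z$ such that, for every $k$, the elements $C_w$ with $\kappa(w)\ge k$ form a basis of $\HH^{\ge k}$.
\item Write operators on $M_k$ in the basis $\{C_w\mid\kappa(w)=k\}$. The algebra of right multiplications is $\C(v)\otimes\RR$, where $\RR$ is an algebra of constant matrices closed under conjugate transposition. The same holds for left multiplications.
\end{enumerate}
\end{thm}

\subsection{A differential equation}
Let $V$ be the Euclidean reflection representation and $\ch$ its open fundamental chamber. Fix $\mu,y\in\ch$. Let $[w]$ denote the standard orthonormal basis of $\C W$. For $x\in V_\C$ put $U(x)[w]=(w\mu,x)[w]$. For $t\in\C$, consider the system
\begin{equation}\label{eq:ode}
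df=\Big(dU+t\sum_{\alpha>0}c_\alpha s_\alpha\frac{d\alpha}{\alpha}\Big)f
\end{equation}
for functions with values in $\C W$, where $s_\alpha$ acts by left multiplication. It is $W$-equivariant. It is integrable, because the Knizhnik--Zamolodchikov system obtained by omitting $dU$ is integrable and $[U(x),s_\alpha]=\alpha(x)U(\alpha^\vee)s_\alpha$.

Put $\delta(x)=\min_\alpha|\alpha(x)|$. We consider solutions on the star-shaped set
\[
D=\{x\in V+i\overline{\ch}\mid \delta(x)>0\}.
\]
The letter $\gamma$ denotes large constants that do not depend on $t$ or $x$.

\begin{lem}\label{lem:F}
There is a fundamental solution $F(x)=G(x)e^{U(x)}$ on $D$, holomorphic in $t$, such that:
\begin{enumerate}
\item $G(x)\to1$ as $\delta(x)\to\infty$ in $D$;
\item $\|G(x)^{-1}\|\le e^{\gamma(1+|t|)}$ whenever $\delta(x)\ge\gamma(1+|t|)$;
\item $F(izy)$ is unitary for $z>0$ and imaginary $t$.
\end{enumerate}
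\end{lem}

\begin{proof}
On the ray $x+i\tau y$, $\tau\ge0$, the system reads $f'=(iU(y)+tB(\tau))f$. Write $\delta=\delta(x)$. Since $\im\alpha(x)\ge0$ for $\alpha>0$, we have $\|B\|\le\gamma/(\delta+\tau)$ and $\|B'\|\le\gamma/(\delta+\tau)^2$. The nonzero entries of $B$ are in positions $(s_\alpha w,w)$, and $(s_\alpha w\mu,y)\ne(w\mu,y)$. Hence there is $Y(\tau)$, with bounds of the same form, such that $[iU(y),Y]=-B$. For $\delta+\tau\ge\gamma(1+|t|)$, the substitution $f=(1+tY)g$ gives
\[
g'=(iU(y)+Z)g,\qquad \|Z\|\le\gamma(1+|t|)^2/(\delta+\tau)^2 .
\]
Let $\Phi$ be a fundamental solution. As $e^{i\tau U(y)}$ is unitary, Gronwall's inequality shows that
\[
N(x)=\lim_{\tau\to\infty}e^{-i\tau U(y)}\Phi(x+i\tau y)
\]
exists, locally uniformly in $t$, and is invertible. It also shows that $G=\Phi N^{-1}$ satisfies (1) and (2).

The parallel transport from $x+i\tau y$ to $x'+i\tau y$ tends to $e^{U(x'-x)}$ as $\tau\to\infty$. So $e^{-U}N$ is constant, and $F=Ge^{U}$ is a solution. Finally, on the ray $x=izy$ the system is
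\begin{equation}\label{eq:radial}
f'=\big(iU(y)+t\Omega/z\big)f .
\end{equation}
Its coefficient is skew-Hermitian for imaginary $t$, so (3) follows from (1).
\end{proof}

Put $v=e^{\pi it}$. We identify the space of solutions with $\HH_v$ by $F[w]\mapsto T_w$. For $s\in S$, let $D_s$ be the set of $x$ such that $\im x$ lies in the open $s$-wall of $\ch$ and $\alpha_s(x)>0$. Given a solution $f$ on $D$, let $\tau_sf$ be the continuation of $sf(sx)$ from $sD$ to $D$ across $D_s$.

\begin{lem}\label{lem:monodromy}
The operator $\tau_s$ is left multiplication by $T_s$. Continuation along the loop $e^{i\theta}x$, $0\le\theta\le2\pi$, is multiplication by $T_{w_0}^2$.
\end{lem}

\begin{proof}
On $D_s$ we have $sF(sx)s=F(x)N$ for a constant matrix $N$. By Lemma~\ref{lem:F}(1), $e^{U(x)}Ne^{-U(x)}\to1$ as $\delta(x)\to\infty$ in $D_s$. In this limit $\alpha_s(\re x)\to+\infty$, while the component of $\re x$ along the wall is arbitrary. So $N$ has diagonal entries $1$, and an off-diagonal entry $N_{w',w}$ vanishes unless $w'\mu-w\mu$ is a negative multiple of $\alpha_s$. This happens only when $w'=sw>w$. Since $\tau_s(F[w])=FN[sw]$, for $sw>w$ we obtain
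\[
\tau_sT_w=T_{sw},\qquad \tau_sT_{sw}=T_w+n_wT_{sw}\quad\text{for some }n_w\in\C.
\]

Let $t\notin\Q$ and $c=L(s)$. Near a generic point of the hyperplane $\alpha_s=0$ there is a basis of solutions $\alpha_s^{\pm tc}h$, with $h$ holomorphic and $sh(sx)=\pm h(x)$. On $D$ we have $0\le\arg\alpha_s\le\pi$, so $\tau_s$ acts on these solutions by $\pm v^{\pm c}$. Thus $(\tau_s-v^c)(\tau_s+v^{-c})=0$, which forces $n_w=v^c-v^{-c}$. By continuity this holds for all $t$.

The $\tau_s$ are the monodromy operators of the positive standard generators of the braid group. The loop $e^{i\theta}x$ represents the square of the positive lift of $w_0$ \cite{De}. This gives the second claim.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:filt}(1)}
Let $d$ be the number of eigenvalues of $\Omega$ on $\C W$ that are $\ge k$, counted with multiplicity, and let $\sigma\ge0$ be their sum. On $\Lambda^d\C W$, where $\Omega$ and $U(y)$ act as derivations, $\sigma$ is the largest eigenvalue of $\Omega$, and it is simple. Let $\eta_0$ be a unit eigenvector. The equation induced by \eqref{eq:radial} has the solution $z^{t\sigma}\eta(z)$, where
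\begin{equation}\label{eq:rec}
\eta(z)=\sum_{j\ge0}\eta_jz^j,\qquad \big(j+t(\sigma-\Omega)\big)\eta_j=iU(y)\eta_{j-1}.
\end{equation}
For $\re t\ge0$ and $j\ge1$, the operator on the left has an inverse of norm at most $1/j$. So $\eta$ is holomorphic in $t$ there, and $\|\eta(z)\|\le e^{\gamma|z|}$.

Let $\varphi(t)=\Lambda^dF(izy)^{-1}z^{t\sigma}\eta(z)\ne0$ be this solution, regarded as an element of $\Lambda^d\HH_v$. Taking $z=\gamma(1+|t|)$, and then letting $z\to0$, Lemma~\ref{lem:F} gives
\begin{equation}\label{eq:phi}
\|\varphi(t)\|\le(1+|t|)^{\sigma\re t}e^{\gamma(1+|t|)}\quad(\re t\ge0),\qquad \|\varphi(t)\|=1\quad(\re t=0).
\end{equation}

Choose a generator $\psi(v)$ of the line $\Lambda^d\HH^{\ge k}$ whose Pl\"ucker coordinates with respect to the basis $C_w$ are polynomials in $v$ with no common zero. Let $m$ be their largest degree. We claim that $m=0$.

As $v\to\infty$ we have $C_w\to T_w$, so $\|\psi\|\asymp v^m$. As $v\to0^+$ we have $C_wT_{w_0}\to T_{ww_0}$, because $C_w$ is bar-invariant and $\overline{T_u}\,T_{w_0}=T_{uw_0}$ for all $u$. Right multiplication by $T_{w_0}$ has determinant $\pm v^\sigma$ on $\HH^{\ge k}$. So $\|\psi\|\asymp v^{-\sigma}$ as $v\to0^+$.

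By Lemma~\ref{lem:monodromy}, $\varphi(t)$ is an eigenvector of $\Lambda^dT_{w_0}^2$ with eigenvalue $v^{2\sigma}$. For generic $t$ this eigenspace is $\Lambda^d\HH_v^{\ge k}$. Hence $\varphi(t)=g(t)\psi(e^{\pi it})$ for a function $g$ that is holomorphic and nonzero on $\re t\ge0$. Put
\[
h(t)=g(t)\,(1+t)^{-\sigma t}\,e^{\pi it(m-\sigma)/2}.
\]
The coordinates of $\psi$ with respect to the basis $T_w$ are Laurent polynomials with no common zero in $\C^\times$, so $\|\psi(e^{\pi it})\|\ge e^{-\gamma(1+|t|)}$. By \eqref{eq:phi}, $h$ is of exponential type on $\re t\ge0$.

For real $\theta$, we have $|g(i\theta)|\asymp e^{-\pi m|\theta|}$ as $\theta\to-\infty$, and $|g(i\theta)|\asymp e^{-\pi\sigma\theta}$ as $\theta\to+\infty$. Also $|(1+i\theta)^{-i\sigma\theta}|\asymp e^{\pi\sigma|\theta|/2}$. Therefore
\[
|h(i\theta)|\asymp e^{-\pi m|\theta|/2}\qquad(\theta\to\pm\infty).
\]
Carlson's theorem \cite[\S5.8]{Ti} says that a holomorphic function of exponential type on $\re t\ge0$ which decays exponentially on the imaginary axis is zero. Thus $m=0$.

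So $\HH^{\ge k}$ is a constant subspace in the coordinates given by the $C_w$. It equals its limit as $v\to\infty$, which is a coordinate subspace by Lemma~\ref{lem:diag}. \qed

\medskip
The proof also shows that
\begin{equation}\label{eq:limit}
\lim_{v\to\infty}C_we_k=\lim_{v\to\infty}T_we_k=\delta_{k,\kappa(w)}T_w .
\end{equation}

\subsection{Proof of Theorem~\ref{thm:filt}(2)}
The algebra of right multiplications defines a morphism $v\mapsto\RR(v)$ from $\mathbb P^1$ to a Grassmannian of subspaces of matrices. We show that the form $\tr(XY)$ is nondegenerate on every $\RR(v)$. The projection onto $\RR(v)$ along its orthogonal complement is then regular on $\mathbb P^1$, hence constant.

For real $v$, the algebra $\RR(v)$ is closed under adjoints in $\HH_ve_k$. By \eqref{eq:limit}, $\RR(\infty)$ is closed under conjugate transposition, so the form is nondegenerate on it. The structure constants of the $C_w$ are bar-invariant, so $\RR(0)=\RR(\infty)$.

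It remains to treat $v=e^{\pi it}$ with $\re t\ge0$. Let $A\subset\C W$ be the $k$-eigenspace of $\Omega$, and let $d=\dim\HH^{\ge k+1}$. The top eigenspace of $\Omega$ on $\Lambda^{d+1}\C W$ is a copy of $A$. The recursion \eqref{eq:rec}, applied to it, gives an injection $A\to\Lambda^{d+1}\HH_v$ that is holomorphic in $t$. Its image is $\Lambda^d\HH_v^{\ge k+1}\wedge\HH_v^{\ge k}$ for generic $t$, hence for all $t$ by part (1). We obtain a holomorphic family of isomorphisms $\Psi(t)$ from $A$ to the specialization of $M_k$.

For generic $t$, a solution $f\in\HH_ve_k$ satisfies $f(zx)=z^{tk}(f_0(x)+O(z))$. Here $f_0$ takes values in $A$ and solves \eqref{eq:ode} with $dU$ omitted. Up to a scalar, $\Psi(t)$ sends $f_0(iy)$ to $f$. The map $f\mapsto f_0$ commutes with the $\tau_s$, and the system without $dU$ commutes with right multiplication by $W$. So $\Psi(t)$ carries the algebra of right multiplications of $A$ into the commutant of the left action of $\HH_v$, which is $\RR(v)$. The two algebras have the same dimension, so they correspond exactly.

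By continuity they correspond for all $t$ with $\re t\ge0$. Hence $\RR(v)$ is semisimple, and the form is nondegenerate on it. The statement for left multiplications follows by applying the anti-automorphism $C_w\mapsto C_{w^{-1}}$. \qed

\begin{cor}\label{cor:strict}
If $x\le_Rw$, then $\kappa(x)\ge\kappa(w)$, with equality only if $x\sim_Rw$. Every constituent $E$ of the right cell of $w$ has $\omega_E=\kappa(w)$.
\end{cor}

\begin{proof}
The inequality and the last sentence follow from part (1). Suppose that $\kappa(x)=\kappa(w)=k$. The $C_u$ with $u\le_Rx$ span a right submodule of $M_k$. By part (2), so do the remaining $C_u$. As $x\le_Rw$, the element $C_w$ cannot be among the latter. So $w\le_Rx$.
\end{proof}

\section{Domino classes}\label{sec:domino}

In this section we fix $r\ge0$ and prove that the fibres of domino insertion with $2$-core $(r,r-1,\dots,1)$ are right-connected.

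We write $w\in W_n$ as a signed word $w_1\cdots w_n$. Right multiplication by $s_0$ changes the sign of $w_1$, and it increases the length if $w_1>0$. Right multiplication by $s_i$ exchanges $w_i$ and $w_{i+1}$, and it increases the length if $w_i<w_{i+1}$.

\subsection{Domino insertion}
A \emph{shape} is a partition $\la$ with the given $2$-core. Place beads at the points $\la_i-i+\frac12$ of $\Z+\frac12$, and call the other points gaps. Adding a domino moves a bead from some $x-1$ to a gap at $x+1$. We call $x$ the \emph{label} of the domino, and write $\la+x$ for the new shape. The domino is horizontal if $x$ is a gap, and vertical otherwise.

The $2$-quotient identifies shapes with bipartitions $(\la^+,\la^-)$, and dominoes with boxes. A box in position $(i,j)$ has content $c=j-i$. Its label is $2c+r+\frac12$ if it lies in $\la^+$, and $2c-r-\frac12$ if it lies in $\la^-$. Each component is recorded by the beads in one class modulo $2$. A \emph{tableau} is a sequence of labels that can be added in turn, starting from the core.

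Suppose that $x$ has just been added. Its \emph{bump} is the following addable label. If $x$ is horizontal, move the highest bead below $x-1$ up by two; this adds a horizontal domino to the next row. If $x$ is vertical, fill the lowest gap above $x+1$; this adds a vertical domino to the next column.

We define tableaux $P(w)$ and $Q(w)$ by the growth rules of \cite{vL,La}. Let $w$ be obtained from $u\in W_{n-1}$ by inserting $\pm n$ in position $j$, and let $Q(u)=(x_1,\dots,x_{n-1})$.
\begin{itemize}
\item The \emph{current label} starts as the largest (for $+n$) or the smallest (for $-n$) label that is addable after $x_1,\dots,x_{j-1}$. Record $x_1,\dots,x_{j-1}$, and then the current label.
\item For $i=j,\dots,n-1$: if $x_i$ differs from the current label, record $x_i$. Otherwise replace the current label by the bump of $x_i$ in the shape of $(x_1,\dots,x_i)$, and record the new label.
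\end{itemize}
Then $Q(w)$ is the recorded sequence, and $P(w)$ is $P(u)$ followed by the final current label.

Let $\K(P)=\{w\mid P(w)=P\}$. Let $\K(P,x)$ be the subset on which $Q(w)$ ends in $x$. A \emph{Knuth move} takes three consecutive letters that are not monotone and exchanges the largest with the smallest. It is a right multiplication by a simple reflection. The following properties are standard (see \cite{vL,SW,La,Ta}).
\begin{enumerate}
\item[(D1)] The map $w\mapsto(P(w),Q(w))$ is a bijection onto the pairs of tableaux of the same shape $\sh w$. We have $Q(w)=P(w^{-1})$. Negating all letters negates all labels.
\item[(D2)] If $x$ is removable from $\sh P$, then $\K(P,x)=d\,\K(P')$, where $d$ is minimal in $dW_{n-1}$ and $P'$ is a tableau of shape $\sh P-x$.
\item[(D3)] We have $w_i>w_{i+1}$ if and only if the $i$th label of $Q(w)$ exceeds the $(i+1)$st.
\item[(D4)] Knuth moves preserve $P(w)$.
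\end{enumerate}

Given $u$, insert $+n$ in positions $n,\dots,1$ and then $-n$ in positions $1,\dots,n$. We call these $2n$ choices the \emph{slots}, in this order. Each resulting word is obtained from the previous one by a right multiplication by a simple reflection that increases the length.

\begin{lem}\label{lem:slots}
The final current label is a weakly decreasing function of the slot.
\end{lem}

\begin{proof}
A positive letter starts at the largest addable label, and a negative letter at the smallest. So it suffices to show that each step weakly preserves the order of two addable labels $y<y'$. Horizontal bumps lower a label and vertical bumps raise it. If $y$ is bumped vertically, then $y'+1$ is a gap above $y+1$, so the new label is at most $y'$. If $y'$ is bumped horizontally, then $y-1$ is a bead below $y'-1$, so the new label is at least $y$.
\end{proof}

\subsection{Knuth moves}
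Fix a tableau $P$ of shape $\la$. Call two removable labels $x,y$ of $\la$ \emph{linked} if they are equivalent under the relation generated by the condition that a Knuth move joins $\K(P,x)$ to $\K(P,y)$.

\begin{lem}\label{lem:link}
Removable labels $x<y$ are linked in each of the following cases:
\begin{enumerate}
\item some $z$ with $x<z<y$ is removable from $\la-x-y$;
\item $y=x+1$, and $z=x+2$ is removable from $\la-x$;
\item $y=x+1$, and $z=y-2$ is removable from $\la-y$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a tableau of shape $\la-x-y-z$, and consider the $w\in\K(P)$ for which $Q(w)$ begins with it. They correspond to the orders in which $x,y,z$ can be added. By (D3) and (D4), the Knuth move on the last three letters is a bijection between the orders that form a valley and those that form a peak.

In (2) the only valley is $zxy$ and the only peak is $yzx$. In (3) they are $xzy$ and $zyx$. In (1), if $z$ cannot come last, they are $zxy$ and $zyx$. If $z$ can come last, we also have the valley $yxz$ and the peak $xyz$. Then either $zxy$ is matched with $zyx$, or both $x$ and $y$ are linked to $z$.
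\end{proof}

\begin{prop}\label{prop:except}
All removable labels of $\la$ are linked, unless $\la$ has one of the following forms.
\begin{enumerate}
\item[(I)] The component $\la^-$ is a nonempty row with last label $x$, the component $\la^+$ is a nonempty column with last label $y$, and $x<y$.
\item[(II)] One component is a $k\times l$ rectangle, $k,l\ge2$, with the box $(k,l)$ removed. The other is a single box, whose label differs by $1$ from that of the missing box.
\end{enumerate}
Removable labels in the same component are always linked.
\end{prop}

\begin{proof}
When two consecutive corners of a partition are removed, a corner appears between them. So the last claim follows from Lemma~\ref{lem:link}(1).

Suppose that not all removable labels are linked. Then both components are nonempty, and no label of one is linked to a label of the other. Let $x<y$ be removable labels in different components. By Lemma~\ref{lem:link}, no removable label lies between them. Moreover, $x+2$ is not removable from $\la-x$, and $y-2$ is not removable from $\la-y$. In other words, within their components, the row of $x$ is the only row of its length, and the column of $y$ is the only column of its height.

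If both components are rectangles, we get a row and a column, and every label of the row is below every label of the column. This is (I). Otherwise one component has exactly two corners, and the other has exactly one, whose label lies between them. The conditions on rows and columns then give (II).
\end{proof}

\subsection{The exceptional shapes}
We now supply the missing edges. Their direction will matter in Section~\ref{sec:cells}.

\begin{prop}\label{prop:edge}
Let $P$ be any tableau of shape $\la$.
\begin{enumerate}
\item Suppose that $\la$ has the form {\rm(I)} with $y>x+1$. Then there are $w\in\K(P,y)$ and $s\in S$ with $w<ws\in\K(P,x)$.
\item Suppose that $\la$ has the form {\rm(I)} with $y=x+1$, or the form {\rm(II)}. Let $x$ and $y=x+1$ be the two removable labels that differ by $1$. Then there are $w\in\K(P,x)$ and $s\in S$ with $w<ws\in\K(P,y)$.
\end{enumerate}
\end{prop}

\begin{proof}
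We first record two computations of bumps.

(a) Consider a shape whose minus component is a row ending in $x'$ and whose plus component is a column ending in $y'$, with $y'\ge x'+5$. For an empty row take $x'=-r-\frac52$, and for an empty column take $y'=r+\frac52$. Then $x'$ and $x'+2$ are beads and $x'+3$ is a gap, so the bump of $x'$ is $x'+2$. Symmetrically, the bump of $y'$ is $y'-2$.

(b) Let $x$ and $y=x+1$ be removable from a shape $\nu$. Then $\nu$ has gaps at $x-1,x$ and beads at $x+1,x+2$. Hence the bump of $x$ in $\nu-y$ is $y$, and the bump of $y$ in $\nu-x$ is $x$. Write $\{z,z'\}=\{x,y\}$, and let $Q(u)$ have shape $\nu-z$ and end in $z'$. If the current label before the last step is $x$ or $y$, then in both cases the final current label is $z$. The last recorded label is $y$ in the first case and $x$ in the second.

\smallskip
\emph{Proof of (1).} Give the letter $i$ the sign of the component that contains the $i$th box of $P$. Consider any word in these letters in which the letters of each sign occur in decreasing order of absolute value. Its letter of largest absolute value starts at the first box of its component, and by (a) it is bumped along that component. By induction on $n$, the word lies in $\K(P)$, and the $i$th box of $Q$ lies in the component given by the sign of $w_i$. Take such a word $w$ with $w_{n-1}<0<w_n$, and take $s=s_{n-1}$.

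\smallskip
\emph{Proof of (2) for the form (I).} Let $z\in\{x,y\}$ be the last label of $P$. Choose $u$ such that $P(u)$ is $P$ without its last label and $Q(u)$ ends in $z'$. Insert $+n$ or $-n$ in position $1$. By (a), the current label before the last step is $y$ or $x$, respectively. Now (b) gives the claim, with $s=s_0$.

\smallskip
\emph{Proof of (2) for the form (II).} Negating all letters negates the labels and reverses the weak order, so it preserves the statement. We may therefore assume that the single box has label $y$. Then $x$ is the label of the box $(k,l-1)$, and the boxes of column $l$ have labels at least $x+4$. The beads that record the second component are $x,x-2,x-4,\dots$ before the single box is added, and $x+2,x-2,x-4,\dots$ afterwards.

Let $P^0$ be the shortest initial segment of $P$ that contains both $(k,l-1)$ and the single box. Let $z\in\{x,y\}$ be its last label. It contains the boxes $(1,l),\dots,(j,l)$ of column $l$, for some $j\ge0$, and the rest of $P$ is $(j+1,l),\dots,(k-1,l)$. Choose $u$ such that $P(u)$ is $P^0$ without its last label, and $Q(u)$ adds, in this order,
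\[
\text{the $(k-1)\times(l-1)$ rectangle};\qquad (k,1),\dots,(k,l-2);\qquad (1,l),\dots,(j,l);\qquad z'.
\]
Let $N=k(l-1)-1$ be the number of boxes in the first two groups. Insert a new largest letter in one of the positions $1,\dots,N+1$, and look at the current label once these $N$ boxes have been processed.

One of the two slots in position $1$ starts at the single box. It is never bumped, so it gives $y$. The negative slot just after the rectangle starts at $(k,1)$. A box of the second group has a label $x'\le x-2$; after it is added, $x'$ and $x'+2$ are beads and $x'+3$ is a gap. So the current label is bumped along row $k$, and this slot gives $x$. By Lemma~\ref{lem:slots}, applied to the first $N$ letters, two consecutive slots give $y$ and $x$, in this order.

The third group does not change these current labels. By (b) we obtain $w<ws$ in $\K(P^0)$ whose last recorded labels are $x$ and $y$, respectively. The two words agree after position $N+1$. In both, the boxes recorded after that position are $(1,l),\dots,(j,l)$ and one last box.

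If $j<k-1$, insert a new largest positive letter in position $N+2$ of both words. It starts at $(1,l)$. For $i\le j$, the box $(i,l)$ has a label $x'\ge x+6$; after it is added, $x'$ and $x'-2$ are gaps and $x'-3$ is a bead. So its bump is $(i+1,l)$, and the new letter ends at $(j+1,l)$. The two new words have the same properties, with $j+1$ in place of $j$. Repeating this step gives the required elements of $\K(P)$.
\end{proof}

\begin{thm}\label{thm:domino}
For every $r\ge0$ and every tableau $P$, the set $\K(P)$ is right-connected.
\end{thm}

\begin{proof}
By (D2) and induction on $n$, each $\K(P,x)$ is right-connected. Propositions~\ref{prop:except} and~\ref{prop:edge} join these sets to one another.
\end{proof}

\section{Cells of type B}\label{sec:cells}

In this section we identify the right cells of $W_n$ and prove the Main Theorem. For a bipartition $\la$, let $E^\la$ be the usual irreducible representation of $W_n$, tensored with the sign character. Thus $E^{((n),\emptyset)}$ is the sign character, which is afforded by the cell $\{1\}$. The dimension of $E^\la$ is the number of tableaux of shape $\la$, and induction from $W_{n-1}$ adds a box in all possible ways. The element $\Omega$ acts on $E^\la$ by
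\begin{equation}\label{eq:omega}
\omega(\la)=-\sum_{\square\in\la^+}\big(2a\,c(\square)+b\big)-\sum_{\square\in\la^-}\big(2a\,c(\square)-b\big).
\end{equation}

\subsection{Non-integral ratios}

\begin{prop}\label{prop:generic}
Let $r<b/a<r+1$. The right cells of $W_n$ are the sets $\K(P)$, and $\K(P)$ affords $E^{\sh P}$.
\end{prop}

\begin{proof}
We use induction on $n$, the case $n=1$ being clear. Let $P'$ be a tableau with $n-1$ boxes, of shape $\mu$. For an addable label $x$, let $P_x$ be $P'$ followed by $x$. By (H3), the set $Y=\bigsqcup_x\K(P_x)$ is a union of right cells and affords $\bigoplus_xE^{\mu+x}$. By \eqref{eq:omega}, $\omega(\mu+x)$ is a strictly decreasing function of $x$. So, by Corollary~\ref{cor:strict}, each set
\[
Y_x=\{w\in Y\mid\kappa(w)=\omega(\mu+x)\}
\]
is a right cell that affords $E^{\mu+x}$. We must show that $Y_x=\K(P_x)$.

The same argument applies to left cells. By Lemma~\ref{lem:leftright}, the bipartition attached to the cells of $w$ contains both $\mu$ and the shape of the first $n-1$ labels of $Q(w)$. If these two shapes differ, it must be $\sh w$. Hence
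\begin{equation}\label{eq:good}
\K(P_x,x')\subset Y_x\qquad\text{for }x'\ne x.
\end{equation}
By (D2) and (H2), $\K(P_x,x)$ lies in a single cell $Y_{\pi(x)}$. We have $|Y_x|=|\K(P_x)|$ and $|\K(P_x,x)|=\dim E^\mu$, so $\pi$ is a permutation of the addable labels of $\mu$. It remains to show that $\pi$ is the identity.

Knuth moves preserve right cells, by (H2) in type $A_2$. So $\pi(x)=x$ if $x$ is linked to another label of $\mu+x$. By Proposition~\ref{prop:except}, $\pi$ can move $x$ only if $\mu+x$ is a single rectangle, or has the form (I), or has the form (II) with $x$ as the single box. Call such labels \emph{candidates}. In the last two cases, Proposition~\ref{prop:edge} gives an edge $w<ws$ in $\K(P_x)$ with exactly one end in $\K(P_x,x)$. Since $\kappa(ws)\ge\kappa(w)$, \eqref{eq:good} shows that
\[
\pi(x)\le x\ \text{ if that end is $ws$},\qquad \pi(x)\ge x\ \text{ if that end is $w$}.
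\]
Suppose that $\pi\ne1$, so that there are at least two candidates.

If both components of $\mu$ are nonempty, then $\mu$ has the form (I), with last labels $x_0<y_0$. The candidates are $x_0+2$ and $y_0-2$, and $y_0\ge x_0+3$. If $y_0=x_0+3$, the smaller candidate is $x=y_0-2$, and Proposition~\ref{prop:edge}(2) gives $\pi(x)\le x$. Otherwise the smaller candidate is $x=x_0+2$, and Proposition~\ref{prop:edge}(1) gives $\pi(x)\le x$. In both cases $\pi$ cannot exchange the two.

Now let $\mu$ have only one nonempty component. The candidates are the first box $p$ of the other component and the unique box $q$ that completes a rectangle. (For $n=2$ two boxes complete a rectangle. One of them corresponds to the cell $\{1\}$ or $\{w_0\}$ and is fixed by $\pi$; let $q$ be the other.) If $p=q-1$, then Proposition~\ref{prop:edge}(2) gives $\pi(p)\le p$. If $p=q+1$, it gives $\pi(p)\ge p$. Otherwise $\mu+p$ has the form (I), and Proposition~\ref{prop:edge}(1) applies. Then either $\mu$ is the row, $p>q$ and $\pi(p)\ge p$; or $\mu$ is the column, $p<q$ and $\pi(p)\le p$. The same part (1) also covers a row with $p=q+1$ and a column with $p=q-1$, where the removable labels of $\mu+p$ differ by $3$ and part (2) does not apply. In every case $\pi(p)\ne q$, a contradiction.
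\end{proof}

Together with Theorem~\ref{thm:domino}, this proves the Main Theorem for $b/a\notin\Z$.

\subsection{Integral ratios}
From now on $b=ma$ with $m$ a positive integer. We write $P_r$ and $\sh_r$ to show the dependence on the core. Let $\approx$ be the equivalence relation on $W_n$ generated by equality of $P_{m-1}$ and equality of $P_m$. By Theorem~\ref{thm:domino}, its classes are right-connected.

\begin{lem}\label{lem:contain}
Each class of $\approx$ lies in a right cell.
\end{lem}

\begin{proof}
Let $r\in\{m-1,m\}$. We show that $\kappa(w)=\omega(\sh_rw)$. The lemma then follows from Theorem~\ref{thm:domino}, (H1) and Corollary~\ref{cor:strict}.

Write \eqref{eq:omega} as $\omega(\la)=\alpha_\la b+\beta_\la a$. Consider the Hecke algebra in which $v^a$ and $v^b$ are replaced by $q$ and $zq^m$, for indeterminates $q,z$. The full twist has the eigenvalues $z^{2\alpha_\la}q^{2(m\alpha_\la+\beta_\la)}$. Let $\varepsilon$ be the sum of its spectral idempotents with $\omega(\la)=k$. Its denominators can be taken to be products of differences between an eigenvalue with $\omega(\la)=k$ and one with $\omega(\la)\ne k$. Up to monomials, these differences have the form $1-z^iq^{-j}$ with $j>0$. So the matrix of multiplication by $\varepsilon$ is a series in monomials $z^iq^{-j}$ with $|i|\le\gamma(1+|j|)$, for some constant $\gamma$.

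For $z>0$ and large $q$ this matrix is an orthogonal projection. Hence no positive power of $q$ occurs. The coefficient $\Pi$ of $q^0$ is a Laurent polynomial in $z$ that is bounded for $z>0$, so it is constant. Setting $z=1$, we see from \eqref{eq:limit} that $\Pi$ is the diagonal projection onto $\{w\mid\kappa(w)=k\}$.

Next choose weights $a',b'$ such that $r<b'/a'<r+1$ and $|b'/a'-m|<1/(2\gamma)$, and such that $\alpha_\la b'+\beta_\la a'$ determines $(\alpha_\la,\beta_\la)$. Put $q=v^{a'}$ and $z=v^{b'-ma'}$. The matrix still tends to $\Pi$ as $v\to\infty$. By \eqref{eq:limit} and Proposition~\ref{prop:generic} for these weights, $\Pi$ is the diagonal projection onto $\{w\mid\omega(\sh_rw)=k\}$.
\end{proof}

To finish, we count. We need two published results.
\begin{enumerate}
\item[(F1)] \cite[Chapter 22]{Lu}. Two bipartitions lie in the same family if and only if their symbols have the same entries, that is, if and only if they have the same multiset of summands in \eqref{eq:omega}. Write the coefficient of $T_1$, as a trace on $\HH$, in the form $\sum_E\chi_E/c_E$. For a family $\F$ there are integers $N$ and $f_\F$ such that $c_E=f_\F v^{2N}+\text{lower terms}$ for all $E\in\F$. Every constructible representation in $\F$ is a sum of $f_\F$ irreducible representations.
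\item[(F2)] \cite{P1,P2}. If a class of $\approx$ is the union of the fibres of $P_{m-1}$ over the distinct tableaux $P^1,\dots,P^h$, then $\bigoplus_iE^{\sh P^i}$ is a constructible representation for $b/a=m$.
\end{enumerate}
Put $\Delta_\F=\sum_{E\in\F}\dim E$. By (F1) and (F2), the relation $\approx$ has exactly $\sum_\F\Delta_\F/f_\F$ classes. The next proof uses Geck's ring of leading matrix coefficients \cite{G2}.

\begin{lem}\label{lem:count}
There are at least $\sum_\F\Delta_\F/f_\F$ right cells.
\end{lem}

\begin{proof}
Fix $\F$, and write $f=f_\F$ and $\Delta=\Delta_\F$. Let $k$ be the common value of $\omega$ on $\F$, and let $e$ be the central idempotent of $\F$. By (F1) and the branching rule, $e$ is a sum of joint spectral idempotents of the full twists of $W_1\subset\dots\subset W_n$. By Lemma~\ref{lem:diag}, multiplication by $e$ tends to the diagonal projection onto a set $\mathbf c\subset\kappa^{-1}(k)$. Different families give disjoint sets.

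For large real $v$, let $\rho$ be the direct sum of the $E\in\F$, written in real orthonormal bases. By (F1), the matrices $v^{-N}\rho(T_w)$ are bounded. Along a sequence $v\to\infty$ they converge to matrices $t_w$. Again by (F1), the $t_w$ with $w\in\mathbf c$ form an orthonormal basis of $\bigoplus_{E\in\F}\operatorname{End}(E)$ for the form $\langle X,Y\rangle=\tr(X^*Y)/f$, and
\[
\langle t_xt_y,t_w\rangle=\lim v^{-N}(T_xT_ye,T_w),\qquad \langle1,t_w\rangle=\lim v^{N}(e,T_w).
\]
These limits are integers, by Lemma~\ref{lem:diag}. So $J=\bigoplus_{w\in\mathbf c}\Z t_w$ is a ring, and its unit is $1=\sum n_wt_w$ with $\sum n_w^2=\Delta/f$.

Suppose that $n_w\ne0$. Put $X=\operatorname{sgn}(n_w)t_w$ and $g=1-2X$. Then
\[
\tr(g^*g)=\Delta-4f|n_w|+4f\le\Delta .
\]
The matrix $X$ is integral over $\Z$, and all $\tr(X^j)=f\langle1,X^j\rangle$ are integers. So its characteristic polynomial has integer coefficients, and $\det g$ is odd. By the inequality of arithmetic and geometric means, $g$ is orthogonal and $|n_w|=1$. The eigenvalues of $X=(1-g)/2$ then have modulus at most $1$, and the product of the nonzero ones is a nonzero integer. So these have modulus $1$, and therefore equal $1$. Thus $X$ is an orthogonal projection.

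We have written $1$ as a sum of $\Delta/f$ nonzero orthogonal projections in $J$. Left multiplication by each of them is an orthogonal projection with integer matrix, so it is diagonal. The supports of these diagonal matrices partition $\mathbf c$. By \eqref{eq:limit}, each matrix, extended by zero, is the limit of left multiplication by some $\pm v^{-N}T_we$ on $M_k$. By Theorem~\ref{thm:filt}(2), it is itself a left multiplication, so it commutes with the right action of $\HH$ on $M_k$. Its support is therefore a union of right cells.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
For $b/a\notin\Z$, the right cells are the sets $\K(P)$, by Proposition~\ref{prop:generic}. For $b/a\in\Z$, Lemmas~\ref{lem:contain} and~\ref{lem:count} show that they are the classes of $\approx$. In both cases they are right-connected by Theorem~\ref{thm:domino}. Taking inverses, every left cell is left-connected.
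\end{proof}

\end{document}
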